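\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title{On the Instability of the Symmetric Fall of a Sphere\\ in a Navier--Stokes Liquid at Large Galilei Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every rotationally symmetric steady fall of a sphere in a Navier--Stokes liquid is nonlinearly unstable when the Galilei number $\lambda$ is large, in the following sense. There are smooth non-symmetric disturbances, smaller than any prescribed power of $1/\lambda$, that grow to the order of $\lambda^{-2}$ times the speed of fall. No spectral or structural hypothesis is made on the steady flow. The proof rests on a description of the wake that is uniform in $\lambda$ and valid for all symmetric solutions. Both results hold also for the flow past a fixed sphere at large Reynolds number.
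\end{abstract}

\section*{Introduction}
A sphere that sinks slowly in a viscous liquid moves along a vertical line, and the flow around it is steady and rotationally symmetric. At larger speeds this motion is no longer observed. For a sphere held in a stream, for example, symmetry is lost at a Reynolds number of about 210, based on the diameter \cite{JP}. Yet a symmetric steady fall exists for every value of the Galilei number $\lambda$ \cite[Theorem 4.7]{Gah}. It is therefore a basic problem to prove that this solution becomes unstable.

The rigorous results on this transition are conditional. Galdi gave criteria for steady \cite{GaS} and time-periodic \cite{GaP} bifurcation from the symmetric fall, in terms of eigenvalues of the linearized operator. To our knowledge, no hypothesis of this kind has been verified analytically. The reason is that the coefficients of the operator are given by the steady flow itself, and very little is known about that flow for large $\lambda$. Computations \cite{For} and formal expansions \cite{Che} indicate a huge eddy resembling Hill's vortex, but such a solution has not been constructed. The classical theory of the wake \cite{Bab}, \cite[Chapter X]{Gab} applies to all solutions, but its constants depend on the solution in an unknown way. It thus describes the flow only beyond an unknown distance, where the wake may be too weak to be unstable.

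Our aim is to prove an instability theorem that needs no assumption on the steady flow. We take the speed of fall as the unit of velocity, and choose the unit of length so that the Dirichlet integral equals 1. The viscosity then becomes $\eps=3/(4\pi\lambda^2)$. In Theorem \ref{th:wake} we show that there is a number $c_0>0$ such that, for small $\eps$, the velocity of \emph{every} symmetric fall satisfies
\[
\Big|v+\frac1{4\pi z}\,e^{-r^2/(4\eps z)}e_z\Big|\le\eps^{1+c_0}
\qquad\text{for }\ \eps^{-1+c_0}\le z\le\eps^{-1}.
\]
Here $z$ is the height above the sphere and $r$ is the distance from the axis. At the near end of this range the Reynolds number of the wake is a positive power of $\lambda$, so that the wake is subject to a shear instability. Our main result, Theorem \ref{th:main}, states that for every $K$ and all small $\eps$ there is a helical disturbance, of size $\eps^K$ in $W^{K,2}$, that drives every solution a distance $\eps$ away from the steady fall in the maximum norm. This is instability in the sense introduced by Grenier \cite{Gre} for boundary layers. The difference is that here the basic flow is not given: it is an arbitrary large solution of the exterior problem.

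We never determine the flow near the sphere. Instead we show that it cannot affect the conclusion. A topological argument proves that the vorticity is small on the streamlines that come from infinity. As in the work of Amick \cite{Am} on plane flow, it combines a maximum principle with the geometry of level sets. We then test the vorticity equation with functions of the stream function, in the spirit of the von Mises transformation. This removes the convective term and shows that the wake is generated by the dissipation, whose total amount is known. The helical instability of jets and wakes goes back to Batchelor and Gill \cite{BG}; see also \cite{Mon}, and \cite{AO} for rigorous results on columns with swirl. We include a proof for the Gaussian profile. Finally, a localization in space and frequency separates the growing wave from whatever happens near the sphere.

One important question remains open. The instability that we find is convective: the wave grows while it is left behind by the sphere. We do not produce an unstable eigenvalue, and so we do not prove that the bifurcations of \cite{GaS,GaP} occur.

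The paper is organized as follows. Section 1 contains the formulation. Section 2 gives estimates that are uniform in $\lambda$, and Section 3 uses them to determine the wake. Section 4 studies the linearization at the Gaussian wake, and Section 5 proves the main theorem.

\section{Formulation of the Problem}
A homogeneous sphere of radius $R_{\mathscr S}$ falls in a liquid of kinematic viscosity $\nu_0$. Let $1+\alpha>1$ be the ratio of their densities and $\lambda=\sqrt{\alpha gR_{\mathscr S}^3}/\nu_0$ the Galilei number. The net weight divided by the density of the liquid is $\mathsf F=\frac43\pi\alpha gR_{\mathscr S}^3$. Given a steady vertical fall with speed $\mathsf U>0$, we use $\mathsf U$ and $\mathsf F/(\nu_0\mathsf U)$ as units of velocity and length. Viscosity and net weight are then both equal to
\[
\eps=\nu_0^2/\mathsf F=3/(4\pi\lambda^2).
\]
Let $a$ be the radius of the sphere in these units, $\Omega=\{|x|>a\}$, and let $(r,\theta,z)$ be cylindrical coordinates with $e_z$ pointing upward. In the frame that translates with the center of the sphere, the equations of motion are
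\begin{equation}\label{eq:NS}
\begin{gathered}
\partial_t\mathbf v+(\mathbf v-\xi)\cdot\nabla\mathbf v=\eps\Delta\mathbf v-\nabla p,\quad \Div\mathbf v=0\quad\text{in }\Omega,\\
\mathbf v=\xi+\varpi\times x\ \text{ on }\partial\Omega,\qquad \mathbf v\to0\ \text{ as }|x|\to\infty,\\
\mathsf M\dot\xi+\int_{\partial\Omega}\mathbb Tn=-\eps e_z,\qquad
\mathsf I\dot\varpi+\int_{\partial\Omega}x\times\mathbb Tn=0 .
\end{gathered}
\end{equation}
Here $\xi,\varpi,\mathsf M,\mathsf I$ are the velocity, angular velocity, mass and moment of inertia of the sphere, $\mathbb T$ is the Cauchy stress, and $n$ is the outer normal to $\Omega$. Time-dependent solutions may be weak. We use only that they satisfy the boundary condition for a.e.\ $t$, solve the momentum equation against solenoidal test functions supported in $\Omega$, and attain their initial data weakly.

A \emph{symmetric fall} is a time-independent solution $\mathbf v=v$ with $\nabla v\in L^2(\Omega)$, $\xi=-e_z$, $\varpi=0$, and $v=v_r(r,z)e_r+v_z(r,z)e_z$. One exists for every $\lambda$; see \cite[Theorem 4.7]{Gah} and \cite[Theorem 1.1]{GaS}.\footnote{A rotationally symmetric solution with $\varpi=0$ has no swirl, by the maximum principle for $rv_\theta$.} We recall the following facts \cite{Bab,Cla}, \cite[Chapter X]{Gab}. The field $v$ is smooth, tends to zero at infinity with all its derivatives, and obeys the energy equality. Moreover, $\curl v$ and its derivatives are $O(e^{-\kappa(|x|-z)})$ for some $\kappa>0$. The constants in these decay properties depend on $v$. We use them only to justify integrations by parts and the maximum principle.

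Set $u=v+e_z$, extend $u$ by zero inside the sphere, and let $\omega=\partial_zv_r-\partial_rv_z$. In our units the energy equality reads
\begin{equation}\label{eq:en}
\|\nabla v\|_2=\|\omega\|_2=1 .
\end{equation}
Since Stokes flow minimizes the dissipation, $6\pi a\le1$. Define
\[
\psi=\int_0^ru_z(r',z)\,r'dr',\qquad\zeta=\frac\omega r,\qquad\tau=\eps z,\qquad
\cL=\Delta+\frac2r\partial_r,\qquad \cL^*=\Delta-\frac2r\partial_r .
\]
Then $\psi$ and $\nabla\psi$ vanish on the sphere, and
\begin{equation}\label{eq:vort}
u\cdot\nabla\zeta=\eps\cL\zeta,\qquad \cL^*\psi=-r^2\zeta,\qquad u\cdot\nabla\psi=0,\qquad|\nabla\psi|=r|u| .
\end{equation}
As $\cL$ is the Laplacian on axisymmetric functions in $\R^5$, the function $\zeta$ obeys the maximum principle, also across the axis.

Put $\cA f=u\cdot\nabla f+\eps\cL^*f$. If $f=F(\psi,\tau)$, then \eqref{eq:vort} gives
\begin{equation}\label{eq:A}
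\eps^{-1}\cA f=F_\tau u_z+F_{\psi\psi}|\nabla\psi|^2-F_\psi r^2\zeta+2\eps F_{\psi\tau}\partial_z\psi+\eps^2F_{\tau\tau}.
\end{equation}
Let $f$ be axisymmetric, of polynomial growth, and vanish with its gradient on $\partial\Omega$. If $f$ also vanishes on the axis, integration by parts yields, for $Z>a$,
\begin{equation}\label{eq:flux}
J_f(Z):=\int_{z=Z}(f\zeta u_z-\eps f\partial_z\zeta+\eps\zeta\partial_zf)=\int_{z<Z}\zeta\,\cA f .
\end{equation}
If instead $f\ge0$ and $\Phi\ge0$ is convex, the contribution of the axis has a favorable sign. Whenever the integrals converge, we obtain
\begin{equation}\label{eq:conv}
\eps\int f\,\Phi''(\zeta)|\nabla\zeta|^2\le\int\Phi(\zeta)\,\cA f,
\qquad\text{and in particular}\qquad\int|\zeta|\,\cA f\ge0 .
\end{equation}

From now on $\eps$ is small and $v$ is an arbitrary symmetric fall. \emph{All constants, and the required smallness of $\eps$, are independent of $v$, and no constant depends on $\eps$.} Integrals are taken with respect to volume in $\R^3$, or area on planes and spheres.

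\section{Preparatory Results}
Let $\bar v=2\psi/r^2-1$. This is the mean of $v_z$ over the horizontal disc of radius $r$ centered on the axis. Let $b$ be four times the Hardy--Littlewood maximal function of $|v|$, taken on each horizontal plane.

\begin{lemma}\label{le:basic}
{\rm(i)} We have $|v|\le b$, and $|\bar v(r',z)|\le b(r,z)$ for $r'\ge r$. Moreover, $|\bar v|\le Cr^{-1/2}$ and $\|b\|_6+\|\nabla b\|_2\le C$.

{\rm(ii)} For $\rho\ge\eps$, $\ \|b\|_{L^2(r<\rho,\,|\tau|<8)}\le C\rho\log(1/\eps)$.

{\rm(iii)} For $|x|\ge2$, $\ |\nabla\zeta|\le C\eps^{-7}$.
\end{lemma}
\begin{proof}
(i) The disc of radius $r'$ about the axis lies in the disc of radius $2r'$ about the given point, which proves the second inequality. The third follows from the trace inequality $\|v\|_{L^4(z=\mathrm{const})}\le C\|\nabla v\|_2$. For the last one, apply the maximal theorem to $v$ and to its difference quotients, as in \cite{Kin}.

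(ii) Let $Z=8/\eps$. If $\rho\le Z$, on each horizontal plane we have
\[
\int_{r<\rho}b^2\le C\rho^2\Big(\log\frac{2Z}\rho\int_{r<Z}|\nabla b|^2+Z^{-2}\int_{r<Z}b^2\Big).
\]
Integrate over $|z|<Z$ and use (i) and H\"older's inequality. If $\rho>Z$, H\"older's inequality suffices.

(iii) The field $\eps u(x+\eps^2\,\cdot)$ solves the steady equations with unit viscosity and is bounded in $W^{1,2}$ of the unit ball. Interior regularity gives $|\nabla^kv|\le C_k\eps^{-1-2k}$ for $|x|\ge1$, and the claim follows.
\end{proof}

We shall often use these consequences of (i):
\begin{equation}\label{eq:gb}
\begin{gathered}
|u|\le2\ \text{ and }\ r^2\le4\psi\quad\text{where }b\le\tfrac12,\\
|u|\le5b\quad\text{where }b>\tfrac14,\qquad r\le C\quad\text{where }\psi\le2 .
\end{gathered}
\end{equation}
The next two lemmas show that $\zeta$ is small far from the sphere and on the outer streamlines.

\begin{lemma}\label{le:far}
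If $R\ge\eps^{-1/2}$ and $t=\eps R$, then $|\zeta|\le C\eps^{1/2}(t^{-3/2}+t^{-2})\log R$ for $|x|\ge R$.
\end{lemma}
\begin{proof}
Let $\chi$ be a standard cut-off function of $|x|/R$, equal to 1 for $R/2\le|x|\le R$ and supported in $R/4<|x|<2R$. Set $X=\|\chi^4\nabla\zeta\|_2+R^{-2}$. By \eqref{eq:en},
\[
\int\chi^4\zeta^2=-\frac12\int r\,\partial_r(\chi^4\zeta^2)\le CX .
\]
The Sobolev inequality then gives $\|\chi^4\zeta\|_6\le CX$. From \eqref{eq:conv} with $f=\chi^8$ and $\Phi=\zeta^2$ we get
\[
\eps\|\chi^4\nabla\zeta\|_2^2\le\frac CR\int\chi^6\zeta^2(1+|v|)
\le\frac CR\big(X+\|v\|_6\|\chi^2\zeta\|_2^{3/2}\|\chi^4\zeta\|_6^{1/2}\big)\le\frac CR(X+X^{5/4}).
\]
Hence $X\le C(t^{-1}+t^{-4/3})$.

Choose a sphere $S$ about the origin, of radius between $R/2$ and $R$, with $\int_S|\nabla\zeta|^2\le CX^2/R$ and $\int_S\omega^2\le C/R$. The second bound gives a point of $S$ where $|\zeta|\le CR^{-5/2}$. Integrating along a meridian and using the Schwarz inequality, we see that the oscillation of $\zeta$ on $S\cap\{r\ge R^{-17}\}$ is at most $CXR^{-1/2}\log R$. On the two remaining caps it is at most $CR^{-3}$, by Lemma \ref{le:basic}(iii). The claimed bound thus holds on $S$. By the maximum principle it holds outside $S$.
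\end{proof}

For $\sigma>0$, let $\cO_\sigma$ be the component of $\{\psi>\sigma\}$ that contains all points with large $r$. The other components belong to eddies, about which we make no claim.

\begin{lemma}\label{le:outer}
If $\sigma\ge\eps^{1/5}$, then $|\zeta|\le C\eps^{1/2}(\sigma^{-2}+\sigma^{-1})$ in $\cO_{2\sigma}$.
\end{lemma}
\begin{proof}
Let $x_0\in\cO_{2\sigma}$ and $M=\zeta(x_0)>0$; negative values are treated in the same way. The component of $\{\zeta>M/2\}$ containing $x_0$ is bounded, so by the maximum principle it reaches $\partial\Omega$. Hence the meridian half-plane contains a simple curve with the following properties. It starts on the axis, it ends as a horizontal half-line, and at each of its points $\psi=0$, or $\zeta>M/2$, or $\psi>2\sigma$. This curve divides the half-plane into a lower part $\Pi^-$ and an upper part $\Pi^+$.

Let $\varphi=\sigma^{-1/2}\varphi_0(\psi/\sigma)$, with $\varphi_0\in C_0^\infty(1,2)$ and $\int\varphi_0^2=1$, and let $f=\varphi^2$. Take a smooth $G$ that equals 0 on $(-\infty,M/4]$ and 1 on $[M/3,\infty)$, with $|G^{(j)}|\le CM^{-j}$. Define $\Theta=G(\zeta)$ in $\Pi^-$ and $\Theta=1$ in $\Pi^+$. Near the support of $f$ this function is smooth, equals 0 far below the sphere, and equals 1 far above it. The field $fu$ is solenoidal and has flux $2\pi$ through horizontal planes. Therefore, with $A=\{M/4<\zeta<M/3\}$,
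\begin{align*}
2\pi=\int fu\cdot\nabla\Theta
&=-\eps\int_{\Pi^-}fG''(\zeta)|\nabla\zeta|^2+\eps\int\Big(\frac2rf\partial_r\Theta-\nabla f\cdot\nabla\Theta\Big)\\
&\le C\eps\int_A\big(M^{-2}f|\nabla\zeta|^2+|\nabla\varphi|^2+\varphi^2r^{-2}\big).
\end{align*}
Choose a convex $\Phi$ that vanishes on $(-\infty,M/8]$, satisfies $\Phi\ge1$ and $\Phi''\ge M^{-2}$ on $[M/4,M/3]$, and obeys $\Phi(\zeta)\le C\min(|\zeta|/M,\zeta^2/M^2)$. By \eqref{eq:conv} and \eqref{eq:A},
\[
1\le C\eps\int_{\sigma<\psi<2\sigma}\Phi(\zeta)\big(\sigma^{-3}r^2|u|^2+\sigma^{-2}r^2|\zeta|+\sigma^{-1}r^{-2}\big).
\]
On this set $C^{-1}\min(\sigma^{2/3},\sigma^{1/2})\le r\le C(1+\sigma^{1/2})$, because $|\bar v|\le Cr^{-1/2}$. Use the quadratic bound for $\Phi$ in the last term, and in the first term where $|v|\le1$. Use the linear bound elsewhere, noting that $|u|^2\le4|v|^3$ where $|v|>1$. By \eqref{eq:en} we obtain
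\[
1\le C\eps(\sigma^{-4}+\sigma^{-2})(M^{-2}+M^{-1}).
\]
Since $\eps\sigma^{-4}\le\eps^{1/5}$, this gives the result.
\end{proof}

We now fix some small powers of $\eps$, with no attempt at optimality:
\[
s=\eps^{1/400},\qquad\tau_1=s^{18},\qquad\tau_2=s^6,\qquad Z_i=\tau_i/\eps,\qquad
\delta=s^{1/48}=\eps^{c_0}.
\]
Thus $c_0=1/19200$.

\begin{lemma}\label{le:tails}
{\rm(i)} For $|x|\ge2Z_1$ we have $|\zeta|\le C\eps^{2/5}(1+r)^{-2}$ and $|v|\le C\eps^{1/8}$.

{\rm(ii)} There is $r_0$ such that, for each $n$ and all small $\eps$,
\[
|\zeta|\le C_n\eps^{1/2}r^{-n}e^{A_n\tau}\quad(r\ge r_0),\qquad
|\zeta|\le C_n(1+r)^{-n}e^{-|z|}\quad(z\le-3Z_1).
\]
\end{lemma}
\begin{proof}
A point with large $r$ lies in $\cO_{r^2/8}$, so there $|\zeta|\le C\eps^{1/2}r^{-2}$ by Lemma \ref{le:outer}. With Lemma \ref{le:far}, this gives the bound for $\zeta$ in (i), even for $|x|\ge Z_1$. We apply the local Biot--Savart estimate
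\[
|v(x)|\le C\Big(\rho\sup_{B_\rho(x)}|\omega|+\rho^{-1/2}\|v\|_6\Big).
\]
The choice $\rho=\eps^{-1/4}$ completes the proof of (i). The choice $\rho=r/2$ shows that $|v|\le\frac12$ for $r\ge r_0$, if $r_0$ is large. We may also assume that $|\bar v|\le\frac12$ there.

For $z\le-2Z_1$ we have $u_z\ge\frac12$, so $e^{(z+2Z_1)/(2\eps)}$ is a supersolution of the equation for $\zeta$. Hence $|\zeta|\le e^{-|z|/(6\eps)}$ for $z\le-3Z_1$. Next, $\cL\psi=4u_z-r^2\zeta$ is bounded for $r\ge r_0$. It follows that $\psi^{-n}e^{A\tau}$ is a supersolution there, if $A=A_n$ is large and $\eps$ is small. On $r=r_0$ the previous bounds give $|\zeta|\le C\eps^{1/2}e^{A\tau}$. Comparison proves the first estimate in (ii), and a geometric mean gives the second.
\end{proof}

By (ii), the region $z\le-3Z_1$ contributes less than any power of $\eps$ to the integrals below, and we shall disregard it. By (i), for $|z|\ge2Z_1$ the function $\psi$ increases with $r$, and $\psi=\frac12r^2(1+O(\eps^{1/8}))$.

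We next show that almost all the dissipation takes place outside the set
\[
\cG=\cO_s\cup\{|z|\ge Z_2\}.
\]

\begin{lemma}\label{le:diss}
For $Z\ge6Z_1$ we have
\begin{equation}\label{eq:L1}
\int_{Z<z<2Z}r^2|\zeta|\le CZ(\eps\tau_1)^{1/2}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:diss}
\int_{\cG}\omega^2\le Cs^2,\qquad\int_{\cG\cap\{\tau\le8\}}(1+r)^n\omega^2\le C_ns .
\end{equation}
\end{lemma}
\begin{proof}
We use three smooth functions.
\begin{itemize}
\item $F(\psi)$ equals 0 for $\psi\le\tau_1$ and $\psi$ for $\psi\ge2\tau_1$, with $0\le F\le\psi_+$, $|F'|\le C$ and $|F''|\le C/\tau_1$.
\item $\vartheta$ increases from 0 to 1 on $[2,3]$ and is constant elsewhere.
\item $\eta$ is non-increasing, equals 1 on $(-\infty,1]$, decays exponentially, and satisfies $\eta''\le C|\eta'|$, with $\eta'<0$ on $[2,4]$.
\end{itemize}
For $Z\ge3Z_1$ we apply $\int|\zeta|\cA f\ge0$ to the non-negative function
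\[
f=\eta(z/Z)\big[F(\psi)+\vartheta(z/Z_1)(\psi-F(\psi))\big],
\]
and estimate the terms in \eqref{eq:A}.

The terms containing $r^2\zeta$ contribute at most $C\eps$. Those containing derivatives of $\vartheta$ are supported where $r\le C\tau_1^{1/2}$ and $2Z_1\le z\le3Z_1$. They contribute at most
\[
CZ_1^{-1}\int(r+\eps)|\omega|\le C\tau_1Z_1^{-1/2}=C(\eps\tau_1)^{1/2}.
\]
For the term containing $F''$, we distinguish $b\le\frac12$ from $b>\frac12$ and use \eqref{eq:gb}. It contributes at most
\[
C\frac\eps{\tau_1}\big\|r|u|^2\big\|_{L^2(\tau_1<\psi<2\tau_1,\,|z|<3Z_1)}
\le C\frac\eps{\tau_1}\big(\tau_1Z_1^{1/2}+\|b\|_6^3\big)\le C(\eps\tau_1)^{1/2}.
\]
Finally, the terms of $\cA f$ containing derivatives of $\eta$ add up to at most $-Z^{-1}|\eta'|(r^2/5-2\eps r)$. This is at most $-Z^{-1}|\eta'|r^2/10$, up to an error supported in $r<20\eps$ whose contribution is $O(\eps^2)$. We conclude that $Z^{-1}\int|\eta'(z/Z)|\,r^2|\zeta|\le C(\eps\tau_1)^{1/2}$, which gives \eqref{eq:L1}.

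Combining \eqref{eq:L1} with Lemma \ref{le:far}, we find, with $t=\eps Z$,
\[
\int_{Z<z<2Z}\omega^2\le C\tau_1^{1/2}(t^{-1/2}+t^{-1})\log Z .
\]
A dyadic sum gives $\int_{z\ge Z_2}\omega^2\le Cs^3\log(1/\eps)$. By Lemmas \ref{le:outer} and \ref{le:tails}(ii), the set $\cO_s\cap\{|z|\le Z_2\}$ contributes at most $C\eps s^{-4}Z_2=Cs^2$. This proves the first bound in \eqref{eq:diss}. The second follows from the Schwarz inequality, because $\int_{\tau\le8}(1+r)^{2n}\omega^2\le C_n$ by \eqref{eq:en} and Lemma \ref{le:tails}(ii).
\end{proof}

\section{The Wake at Large Galilei Number}
We identify radial functions of $y\in\R^4$ with functions of $\psi=|y|^2/2$. The Laplacian of $\R^4$ then becomes $2\psi\partial_\psi^2+4\partial_\psi$. Let $\Gamma=(4\pi\tau)^{-2}e^{-\psi/(2\tau)}$ be the heat kernel of $\R^4$. We first determine the wake in a weak sense.

\begin{lemma}\label{le:dual}
Let $\tau_2\le\tau_*\le8$, and let $g_*\in C_0^\infty(\R^4)$ be radial with $\|g_*\|_{C^4}\le1$. Set $g=e^{(\tau_*-\tau)\Delta}g_*$ and $F=\psi g(\psi,\tau)$. Then
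\[
\Big|J_F(\tau_*/\eps)+\eps\int_{\R^4}\Gamma(y,\tau_*)g_*(y)\,dy\Big|\le C\eps s^{1/4}.
\]
\end{lemma}
\begin{proof}
The integral in the statement equals $g_0:=g(0,0)$. By \eqref{eq:flux}, \eqref{eq:en} and \eqref{eq:diss},
\[
J_\psi(\tau_*/\eps)=-\eps\int_{\tau<\tau_*}\omega^2=-\eps+O(\eps s^2).
\]
It therefore suffices to prove $|J_{F_1}(\tau_*/\eps)|\le C\eps s^{1/4}$, where $F_1=\psi(g-g_0)$.

As a function of $(\psi,\tau)$, $g$ is bounded in $C^2$. We extend it to $\psi<0$ with the same property. For $\psi\ge0$ we have $\partial_\tau F_1+2\psi\,\partial_\psi^2F_1=0$. Hence the first two terms of \eqref{eq:A} for $F_1$ add up to $\partial_\psi^2F_1\,(|\nabla\psi|^2-2\psi u_z)$, and
\begin{equation}\label{eq:null}
\big||\nabla\psi|^2-2\psi u_z\big|=r^2\big|v_r^2+u_z(v_z-\bar v)\big|\le Cr|\nabla\psi|\,b .
\end{equation}

To remove the eddies, take $\chi\in C_0^\infty(-2,3)$ with $\chi=1$ on $[-1,2]$. Let $f=F_1$ in $\cO_s$, and $f=\chi(\psi/s)F_1$ elsewhere. The two expressions agree near $\partial\cO_s$. Also, $f=F_1$ in all of $\cG$, and $f$ is admissible in \eqref{eq:flux}. We must thus show that
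\[
\int_{\tau<\tau_*}|\zeta|\,|\eps^{-1}\cA f|\le Cs^{1/4}.
\]

\emph{Inside $\cG$.} Here $\psi\ge0$. By \eqref{eq:A} and \eqref{eq:null}, the integrand is at most $C(1+r)^3|\omega|\,(b+b^3+|\omega|+\eps^2)$. Lemma \ref{le:basic}(ii), summed over dyadic values of $\rho$, gives $\|(1+r)^{-2}b\|_{L^2(|\tau|<8)}\le C\log(1/\eps)$. By \eqref{eq:diss}, the integral is at most $Cs^{1/2}\log(1/\eps)$.

\emph{Outside $\cG$.} Here $|\tau|\le s$, and only the set $E=\{|\psi|\le3s,\ |z|\le Z_2\}$ contributes. On $E$ we have $r\le C$. Viewed as a function of $(\psi,\tau)$, $f$ satisfies
\[
|f_\psi|\le Cs,\qquad|f_{\psi\psi}|+|f_{\psi\tau}|\le C,\qquad|f_\tau|+|f_{\tau\tau}|\le C|\psi| .
\]
Where $0\le\psi\le2s$ we may use \eqref{eq:null}. We claim that $b>\frac14$ at all other points. If $\psi<0$, this holds because $|\bar v|>1$. If $\psi>2s$ at a point outside $\cO_s$, then $\psi(r',z)\le s$ for some $r'>r$. But $b\le\frac14$ would imply $\psi(r',z)\ge\frac38r'^2\ge\frac35\psi(r,z)>s$. This proves the claim. At such points $|\psi||u|+|\nabla\psi|^2\le Cr|\nabla\psi|b$.

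In all cases the integrand is therefore at most
\[
C\big(|\omega||\nabla\psi|\,b+s\omega^2+\eps|\omega|(b+\eps)\big).
\]
The last two terms contribute $O(s)$. It remains to bound $\|b\nabla\psi\|_{L^2(E)}$. Where $b\le\frac12$, both $r$ and $|\nabla\psi|$ are at most $Cs^{1/2}$, and Lemma \ref{le:basic}(ii) gives the bound $Cs\log(1/\eps)$.

To treat $E'=E\cap\{b>\frac12\}$, let $h$ be the truncation of $\psi$ at $\pm3s$. Let $\vartheta$ be the product of $\min(1,(4b-1)_+)$ and a fixed cut-off function of $r$ equal to 1 on $E$. The support of $\vartheta$ is compact and has measure at most $C$, and $u$ is bounded in $L^2$ on it. Since $\Delta\psi=2u_z-r\omega$,
\[
\int_{E'}|\nabla\psi|^2\le\int\vartheta\,\nabla h\cdot\nabla\psi=-\int h\,(\vartheta\Delta\psi+\nabla\vartheta\cdot\nabla\psi)\le Cs .
\]
As $|\nabla\psi|\le Cb$ on $E'$, we conclude that
\[
\|b\nabla\psi\|_{L^2(E')}\le\|b\|_6\|\nabla\psi\|_{L^2(E')}^{1/2}\|\nabla\psi\|_{L^6(E')}^{1/2}\le Cs^{1/4}.\qedhere
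\]
\end{proof}

We can now prove the first of our two theorems. Put
\[
W(r,\tau)=\frac{\eps}{4\pi\tau}\,e^{-r^2/(4\tau)}.
\]

\begin{theorem}\label{th:wake}
There is $\eps_0>0$ such that, if $\eps<\eps_0$, every symmetric fall satisfies
\[
|v(x)+W(r,\eps z)e_z|\le\eps^{1+c_0}\qquad\text{for all }r\ge0\text{ and }\eps^{c_0}\le\eps z\le1 .
\]
\end{theorem}
\begin{proof}
We work in the slab $\delta/8\le\tau\le8$ and set $D=\zeta+2\pi\eps\,\Gamma(\psi,\tau)$. We have $\cL\psi=4u_z-r^2\zeta$, and $\Gamma$ solves the heat equation. Lemma \ref{le:tails}(i) therefore gives
\begin{equation}\label{eq:res}
|u\cdot\nabla D-\eps\cL D|\le C\eps^{2+1/8}\delta^{-10}e^{-\psi/32}\le\eps^{2+1/9}e^{-\psi/32}.
\end{equation}
Write $\tn f$ for the $L^2$ norm of $rf$ on the horizontal plane at height $\tau/\eps$.

\emph{Step 1: an inequality on each plane.} On such a plane we regard $D$ as a radial function of $y\in\R^4$. Since $dy$ corresponds to $2\pi\psi u_z$ times the area element, $\|D\|_{L^2(\R^4)}$ is comparable to $\tn D$, and $\|\nabla_yD\|_{L^2(\R^4)}\le C\tn{\nabla D}$. If $g_*$ is radial and supported in $|y|\le2/\delta$, Lemma \ref{le:dual} yields
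\[
\Big|\int_{\R^4}g_*D\,dy\Big|\le C\|g_*\|_{C^4}\big(\eps\delta^{12}+\eps\delta^{-2}\tn{\nabla D}\big).
\]
Here $\delta^{12}=s^{1/4}$. The last term comes from $\eps F\partial_zD$ in $J_F$. The remaining viscous terms of $J_F$ are $O(\eps^{4/3})$ by Lemma \ref{le:tails}.

Let $\varrho$ be a radial mollifier of width $\delta$. It maps $L^2(\R^4)$ to $C^4$ with norm at most $C\delta^{-6}$. By duality, the last inequality bounds $\varrho*D$ in $L^2(|y|<1/\delta)$. For $|y|>1/\delta$ the norm of $\varrho*D$ is $O(\eps^2)$, by Lemma \ref{le:tails}(ii). Since $\|D-\varrho*D\|_2\le C\delta\|\nabla_yD\|_2$, we obtain
\begin{equation}\label{eq:slice}
\tn D\le C\delta\tn{\nabla D}+C\eps\delta^6 .
\end{equation}

\emph{Step 2: an energy estimate.} Let $I'\subset I\subset[\delta/8,8]$ be intervals whose endpoints are at least $\delta/C$ apart, and let $\chi(\tau)$ be a corresponding cut-off function. For $f=\psi\chi$, formula \eqref{eq:A} gives $|\cA f|\le C\eps\delta^{-1}(r^2+\eps^2)$. Multiply the equation for $D$ by $fD$, and use \eqref{eq:res} and $|D|\le C\eps^{2/5}(1+r)^{-2}$. The result is
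\begin{equation}\label{eq:cacc}
\int_{I'}\tn{\nabla D}^2d\tau\le C\delta^{-1}\int_I\tn D^2d\tau+\eps^{2+1/5}.
\end{equation}
Together with \eqref{eq:slice}, this implies
\[
\int_{I'}\tn D^2d\tau\le C\delta\int_I\tn D^2d\tau+C\eps^2\delta^{12}.
\]
Initially $\tn D\le C$, and $\delta$ is a fixed power of $\eps$. A fixed number of iterations, followed by \eqref{eq:cacc}, thus gives
\[
\int_{\delta/4}^4\tn{\nabla D}^2d\tau\le C\eps^2\delta^{11}.
\]

\emph{Step 3: a pointwise bound for the vorticity.} There are two planes, with $\tau\in(\delta/4,\delta/2)$ and $\tau\in(2,4)$, on which $\tn{\nabla D}\le C\eps\delta^5$. Integrating $\partial_rD$ from infinity, we get $|D|\le C\eps\delta^5\psi^{-1/2}$ on them. Between the planes,
\[
(u\cdot\nabla-\eps\cL)\psi^{-1/2}=\eps\Big[\tfrac12\psi^{-3/2}(4u_z-r^2\zeta)-\tfrac34\psi^{-5/2}|\nabla\psi|^2\Big]\ge\tfrac14\eps\psi^{-3/2}.
\]
By \eqref{eq:res} and comparison, the same bound for $D$ holds there. Now $\partial_rW=-2\pi\eps r\,\Gamma(r^2/2,\tau)$ and $\psi=\frac12r^2(1+O(\eps^{1/8}))$. Hence
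\begin{equation}\label{eq:om}
|\omega-\partial_rW|\le C\eps\delta^5\qquad\text{for }\delta/2\le\tau\le2 .
\end{equation}

\emph{Step 4: the velocity.} Fix $x$ with $\delta\le\tau\le1$. We compare the Biot--Savart integral for $v(x)$ with that for the columnar field $-W(\cdot,\tau)e_z$, in which $\tau$ is frozen. The kernel is $O(|x-x'|^{-2})$.

Consider first $|z'-z|\le\eps^{-9/10}$. By \eqref{eq:om}, the two vorticities differ there by at most $C\eps\delta^5$. So the part $r'\le1/\delta$ contributes at most $C\eps\delta^4$ to the difference. The part $r'>1/\delta$ contributes $O(\eps^2)$, by Lemma \ref{le:tails}(ii).

For $|z'-z|>\eps^{-9/10}$ we estimate the two integrals separately. The columnar one is $O(\eps^{3/2})$. By \eqref{eq:en} and Lemma \ref{le:tails}(ii) we have $\int_{\tau'\le8}|\omega|\le C\eps^{-1/2}$, so this region contributes $O(\eps^{13/10})$. For $Z\ge8/\eps$, \eqref{eq:en} and \eqref{eq:L1} give $\int_{Z<z'<2Z}|\omega|\le CZ\eps^{1/2}$. These regions contribute $O(\eps^{3/2})$ in total. Altogether $|v+We_z|\le C\eps\delta^4\le\eps^{1+c_0}$.
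\end{proof}

\begin{remark}
At the station $\tau$ the wake has depth $\eps/(4\pi\tau)$ and width $2\sqrt\tau$. Its Reynolds number is thus $1/(2\pi\sqrt\tau)$. The theorem reaches stations where this number is of order $\lambda^{c_0}$, and this is what makes it useful for stability.
\end{remark}

\section{The Linearization at the Gaussian Wake}
Let $U=-e^{-r^2}$ and $V_0=Ue_z$. Denote by $\mathbb P$ the Helmholtz projection in $\R^3$, and put $V_0\odot w=V_0\otimes w+w\otimes V_0$. On solenoidal fields we consider
\[
\sL_\nu w=\nu\Delta w-\mathbb P\Div(V_0\odot w)=\nu\Delta w-\mathbb P\big(U\partial_zw+(\nabla U\cdot w)e_z\big).
\]
An \emph{unstable mode} is a solenoidal field $w(x_1,x_2)e^{ikz}$, with $k\in\R\setminus\{0\}$ and $0\ne w\in L^2(\R^2)$, which is an eigenfunction of $\sL_0$ for an eigenvalue $\Lambda$ with $\Re\Lambda>0$. Let $\sigma_*$ be the supremum of $\Re\Lambda$ over all unstable modes. The energy identity shows that $\sigma_*\le\|\nabla U\|_\infty$.

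The existence proof below follows the classical method of perturbing a neutral mode; see \cite{BG}, and \cite{Lin} for plane flows.

\begin{lemma}\label{le:mode}
Unstable modes exist, so that $\sigma_*>0$. Each of them is smooth, decays exponentially in $r$ with all its derivatives, and has no axisymmetric component.
\end{lemma}
\begin{proof}
A mode and its pressure $q$ satisfy
\[
(\Lambda+ikU)w=-(\nabla U\cdot w)e_z-\nabla q,\qquad\Delta q=-2ik\,\nabla U\cdot w .
\]
Thus the horizontal part of $w$ is one derivative smoother than $\nabla U\cdot w$, and smoothness follows by induction. The decay follows from $k\ne0$.

Consider the component with azimuthal factor $e^{im\theta}$, and write $\Lambda=-ik\mathsf c$. Then $\phi=rw_r$ solves the equation of Batchelor and Gill,
\begin{equation}\label{eq:Ray}
-(P\phi')'+\frac\phi r+\frac{Q'}{U-\mathsf c}\,\phi=0,\qquad P=\frac r{m^2+k^2r^2},\quad Q=PU' .
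\end{equation}
Conversely, let $\phi$ be a solution with $\Im\mathsf c\neq0$ and
\[
\|\phi\|_k^2:=\int_0^\infty(P|\phi'|^2+|\phi|^2/r)\,dr<\infty .
\]
Setting $q=-ikP[(U-\mathsf c)\phi'-U'\phi]$, we recover an $L^2$ eigenfunction from the momentum equations. If $m=0$, then $Q'<0$. Multiplying \eqref{eq:Ray} by $\bar\phi$ and taking imaginary parts gives $\phi=0$, and hence $w=0$.

Now let $m=1$ and $k>0$. Put $t=r^2$, and let $t_k\in(0,1)$ be the positive root of $1-t-k^2t^2=0$. With $U_k=-e^{-t_k}$, a computation gives
\[
\mathsf K_k:=-\frac{Q'}{U-U_k}=4r\,B(t-t_k)\,\frac{k^2t+1/t_k}{(1+k^2t)^2}>0,\qquad B(y)=\frac y{e^y-1}.
\]
Let $\kappa(k)$ be the maximum of $\int\mathsf K_k|\phi|^2dr$ over $\|\phi\|_k=1$. It is the top eigenvalue of a compact Sturm--Liouville problem. Hence it is simple, has a positive eigenfunction, and depends continuously on $k>0$.

As $k\to\infty$ we have $r\mathsf K_k\le4B(-1)k^{-2}(1+1/(4t_k))\to0$, so $\kappa(k)\to0$. As $k\to0$, the function $\phi=re^{-r^2/2}$ satisfies $\|\phi\|_k\to1$. Since $B$ is convex, Jensen's inequality gives
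\[
\int_0^\infty\mathsf K_k\phi^2dr\to2\int_0^\infty B(t-1)\,te^{-t}dt\ge2B(1)=\frac2{e-1}>1 .
\]
Therefore $k_0=\sup\{k:\kappa(k)>1\}$ is finite and positive, and $\kappa(k_0)=1$. Let $\phi_0$ be the normalized positive eigenfunction at $k_0$.

Write $\mathsf c=U_k+\varsigma$, so that
\[
\frac{Q'}{U-\mathsf c}=-\mathsf K_k-\varsigma\,\frac{\mathsf K_k}{U-U_k-\varsigma}.
\]
Functions with bounded $\|\cdot\|_k$ are uniformly H\"older continuous near $r=\sqrt{t_k}$, and $U'>0$ there. By Plemelj's formula, the sesquilinear form defined by the last fraction is norm-continuous in $(k,\varsigma)$ near $(k_0,0)$, up to the boundary of $\{\Im\varsigma\ge0\}$. The Lyapunov--Schmidt procedure then reduces \eqref{eq:Ray} to the scalar equation
\[
\varsigma=\frac{1-\kappa(k)}{\beta(k,\varsigma)} .
\]
Here $\beta$ is continuous, and $\Im\beta(k_0,0)$ is the value of $\pi\mathsf K_{k_0}\phi_0^2/U'$ at $r=\sqrt{t_{k_0}}$, which is positive. Take $k$ close to $k_0$ with $\kappa(k)>1$. The right-hand side maps a small closed upper half-disc into its interior. Brouwer's theorem provides a solution with $\Im\varsigma>0$, and then $\Re\Lambda=k\,\Im\varsigma>0$.
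\end{proof}

We also need to know that, for small viscosity, no solution grows appreciably faster than $e^{\sigma_*t}$. For related results on the torus, see \cite{SF}.

\begin{lemma}\label{le:lin}
Let $\gamma>\sigma_*$. For all sufficiently small $\nu>0$ and all $T>0$, every solenoidal solution $Y\in L^2(0,T;L^2)$ of $\partial_tY=\sL_\nu Y+f_1+f_2$ satisfies
\[
\|e^{-\gamma t}Y\|_{L^2L^2}\le C_\gamma\big(\|Y(0)\|_2+\|e^{-\gamma t}f_1\|_{L^2L^2}+\nu^{-1/2}\|e^{-\gamma t}f_2\|_{L^2H^{-1}}\big).
\]
\end{lemma}
\begin{proof}
If $\sL_\nu$ is replaced by $\sL_\nu-M$, with $M$ a large constant, the energy inequality gives this bound for the corresponding solution $Y^0$. The difference $Y-Y^0$ solves the original equation with zero initial data and force $MY^0$. By Plancherel's theorem in $t$, it thus suffices to bound $(\Lambda-\sL_\nu)^{-1}$ on $L^2$, uniformly for $\Re\Lambda\ge\gamma$ and small $\nu$. An a priori bound is enough, by continuation from large $\Lambda$. We may take the Fourier transform in $z$. Thus $\partial_z=ik$, and Sobolev norms on $\R^2$ carry the weight $(1+k^2+\xi_1^2+\xi_2^2)^{1/2}$.

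Suppose that the bound fails. Then there are sequences, whose index we omit, with $\nu\to0$, $\Re\Lambda\ge\gamma$, $\|w\|_2=1$ and $\|f\|_2\to0$, such that
\[
Aw+\mathsf ae_z+\nabla q=f,\qquad\Delta q=-2ik\mathsf a,\qquad
A:=\Lambda+ikU-\nu\Delta,\quad\mathsf a:=\nabla U\cdot w .
\]
The energy identity gives $\|\mathsf a\|_2\ge\gamma/2$ and $\nu\|\nabla w\|_2\to0$. Also $\|\nabla q\|_2\le2\|\mathsf a\|_2$. Taking the scalar product of the equation with $\nabla U$, we find that $g:=A\mathsf a+\nabla U\cdot\nabla q$ tends to 0 in $L^2$. When we apply $\Delta$, the two terms $\pm2ik\nabla U\cdot\nabla\mathsf a$ cancel, and we obtain
\[
A\Delta\mathsf a=\Delta g-ik(\Delta U)\mathsf a-2\nabla^2U:\nabla^2q-\nabla\Delta U\cdot\nabla q .
\]
The last three terms are bounded in $H^{-1}$.

The operator $A^{-1}$ has norm at most $1/\gamma$ on $L^2$. It commutes with multiplication by $k$, and $[\partial_j,A]=ik\,\partial_jU$. Hence it is uniformly bounded on $H^1$ and $H^2$ and, by duality, on $H^{-1}$ and $H^{-2}$. It follows that $\mathsf a$ is the sum of a sequence bounded in $H^1$ and a sequence tending to 0 in $L^2$. In particular, $k$ is bounded. Since $|\mathsf a|\le|\nabla U||w|$, along a subsequence $\mathsf a$ converges strongly in $L^2$ to a non-zero limit.

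Consequently $w$ has a non-zero weak limit, and the equation shows that $\Lambda$ is bounded. If $k\to0$, then $\nabla q\to0$ in $L^2$, because its symbol is bounded and tends to zero a.e. The horizontal part of the limit of $w$ then vanishes, and so does the limit of $\mathsf a$, which is impossible. If $k$ has a non-zero limit, we obtain an unstable mode with $\Re\Lambda\ge\gamma>\sigma_*$. This is again a contradiction.
\end{proof}

\section{Instability of the Symmetric Fall}
We have no control on disturbances near the sphere, and through the pressure they act on the wake at once. However, their effect there varies slowly with $z$, while the unstable mode oscillates. The following operators exploit this difference.

Fix an even $\chi\in C_0^\infty(-1,1)$ with $\chi=1$ on $[-\frac12,\frac12]$. For small $\nu$ and $j=0,1,\dots$, set
\[
\chi_j=\chi(2^j\nu^2|x|),\qquad P_j=1-\chi\Big(\frac{-i\partial_z}{8^j\nu}\Big),\qquad\cQ=\curl(-\Delta)^{-1},
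\]
\[
\sT_jw=\cQ P_j(\chi_j\curl w),\qquad y_j(w)=\|P_j(\chi_jw)\|_2 .
\]
The operator $\sT_j$ annihilates gradients and depends only on the values of $w$ in the ball $\mathcal B=\{|x|<\nu^{-2}\}$. We write $O(\nu^\infty)$ for a quantity that is $O(\nu^n)$ for every $n$. Constants may depend on $j$.

\begin{lemma}\label{le:loc}
Let $w$ be solenoidal with $|w|\le\eta\le2$ in $\mathcal B$. Let $j\ge1$ and $y=y_{j-1}(w)$. Then $\|\sT_jV_0\|_2+\|\sT_j\Delta V_0\|_2=O(\nu^\infty)$ and, up to terms $O(\nu^\infty)$,
\begin{align*}
&\|\sT_jw-P_j(\chi_jw)\|_2\le C\nu y,\qquad
\|[\sT_j,\partial_z]w\|_2\le C\nu^2y,\\
&\|[\sT_j,\Delta]w\|_{H^{-1}}\le C\nu y,\qquad
\|\sT_j\Div(w\otimes w)\|_{H^{-1}}\le C\eta y,\\
&\|\sT_j\Div(V_0\odot w)-\mathbb P\Div(V_0\odot\sT_jw)\|_{H^{-1}}\le C\nu y .
\end{align*}
\end{lemma}
\begin{proof}
Let $\mathsf d$ be a derivative of $\chi_j$ of order $l\ge0$. On its support $w=\chi_{j-1}w=w^\flat+w^\sharp$, where $w^\sharp=P_{j-1}(\chi_{j-1}w)$. Both parts are bounded by $C\eta$, and $\|w^\sharp\|_2=y$. The $z$-frequencies of $w^\flat$ and of $w^\flat\otimes w^\flat$ are at most $8^j\nu/4$. The operator $P_j$ removes those below $8^j\nu/2$, and the Fourier transform of $\mathsf d$ in $z$ is $O(\nu^\infty)$ outside $[-\nu,\nu]$. Therefore, up to $O(\nu^\infty)$,
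\begin{equation}\label{eq:loc}
\|P_j(\mathsf dw)\|_2\le C\nu^{2l}y,\qquad\|P_j(\mathsf d\,w\otimes w)\|_2\le C\nu^{2l}\eta y .
\end{equation}
The statement about $V_0$ follows in the same way, since $V_0$ does not depend on $z$.

On the range of $P_j$, the operators $\cQ$ and $\nabla\Delta^{-1}$ gain one derivative and have norm at most $C/\nu$. Moreover $\cQ\curl=\mathbb P$. Moving $\chi_j$ inside the derivatives, we get
\[
\sT_jw=P_j(\chi_jw)-\nabla\Delta^{-1}P_j(\nabla\chi_j\cdot w)-\cQ P_j(\nabla\chi_j\times w),
\]
\[
[\sT_j,\partial_z]w=-\mathbb PP_j(\partial_z\chi_j\,w)+\cQ P_j(\nabla\partial_z\chi_j\times w).
\]
Similarly, $[\sT_j,\Delta]w$ is a sum of terms $\cQ\,\partial^\alpha P_j(\mathsf dw)$ with $|\alpha|\le2$ and $l\ge1$. For a tensor $S$, the difference $\sT_j\Div S-\mathbb P\Div P_j(\chi_jS)$ is a sum of terms $\cQ\,\partial^\alpha P_j(\mathsf dS)$ with $|\alpha|\le1$ and $l\ge1$. All the estimates now follow from \eqref{eq:loc}, because $P_j$ commutes with multiplication by $V_0$.
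\end{proof}

We come to our main result.

\begin{theorem}\label{th:main}
For every $K\in\mathbb N$ there are $\eps_K>0$ and an integer $m\ne0$ with the following property. Let $\eps=3/(4\pi\lambda^2)<\eps_K$, and let $v$ be any symmetric fall. Then there is a solenoidal field $\varphi\in C_0^\infty(\Omega)$, with azimuthal wave number $m$ and
\[
\|\varphi\|_{W^{K,2}}\le\eps^K,
\]
such that every solution of \eqref{eq:NS} on $(0,1/\eps)$ with initial data $\mathbf v=v+\varphi$, $\xi=-e_z$, $\varpi=0$ satisfies
\[
\operatorname*{ess\,sup}_{0<t<1/\eps}\|\mathbf v(t)-v\|_{L^\infty(\Omega)}\ge\eps .
\]
\end{theorem}
\begin{proof}
\emph{Step 1: local variables.} Let
\[
\tau_0=2\eps^{c_0},\qquad x_0=\frac{\tau_0}\eps\,e_z,\qquad d=2\sqrt{\tau_0},\qquad w_0=\frac\eps{4\pi\tau_0},\qquad\nu=\frac\eps{w_0d}=2\pi\sqrt{\tau_0}.
\]
Note that $\nu$ is a constant times a fixed power of $\eps$. Set $V(x)=w_0^{-1}v(x_0+dx)$. By Theorem \ref{th:wake}, $|V|\le2$ in $\mathcal B$. With $\beta=1/w_0\ge\nu^{-4}$, this field solves
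\[
\beta\partial_zV+\Div(V\otimes V)+\nabla p=\nu\Delta V .
\]
By Lemma \ref{le:loc}, $(\beta\partial_z-\nu\Delta)\sT_jV=f_1+f_2$, where
\[
\|f_1\|_2\le C\beta\nu^2y_{j-1}(V),\qquad\|f_2\|_{H^{-1}}\le Cy_{j-1}(V),
\]
up to $O(\nu^\infty)$. The $z$-frequencies of $\sT_jV$ exceed $\nu$. The Fourier transform thus gives
\[
\|\sT_jV\|_2\le(\beta\nu)^{-1}\|f_1\|_2+C(\beta\nu^2)^{-1/2}\|f_2\|_{H^{-1}}\le C\nu\,y_{j-1}(V)+O(\nu^\infty).
\]
The same bound holds for $y_j(V)$, and $y_0(V)\le C\nu^{-3}$. By induction,
\begin{equation}\label{eq:slow}
\|\sT_j(V-V_0)\|_2\le C\nu^{j-3}.
\end{equation}

\emph{Step 2: the disturbance.} Fix an integer $K'\ge K+2K/c_0+1$, and put $\mu=\nu^{K'}$ and $N=4K'+16$. As in \cite{Gre}, we use a mode whose growth is nearly maximal. By Lemma \ref{le:mode} we can choose $\gamma>\sigma_*$ and an unstable mode $\hat w$, with a single azimuthal wave number $m\ne0$, whose eigenvalue satisfies
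\begin{equation}\label{eq:gap}
(K'+4)(\gamma-\Re\Lambda)\le\tfrac18\Re\Lambda .
\end{equation}
These choices depend only on $K$, and so may the constants below.

Let $\phi$ be the field $\curl(\chi_{2N+1}\cQ\hat w)$, normalized by $\|\phi\|_2=1$. Then
\begin{equation}\label{eq:packet}
\|(\sL_\nu-\Lambda)\phi\|_2\le C\nu,\qquad\|\sT_j\phi-\phi\|_2=O(\nu^\infty)\quad(j\le2N).
\end{equation}
Indeed, the errors caused by the cut-off have relative size $\nu^2$, and the viscous term has size $\nu$. Moreover $\sT_j\phi=P_j\phi$, and the $z$-frequencies of $\phi$ are concentrated at $k\neq0$. Since $m\ne0$, we also have $\|\Re(e^{i\alpha}\phi)\|_2^2=\frac12$ for all real $\alpha$. We define
\[
\varphi(x)=w_0\,\mu\,\Re\phi\Big(\frac{x-x_0}d\Big).
\]
Then $\|\varphi\|_{W^{K,2}}\le C\nu^{K'-K}\le\eps^K$. Finally, define $T=O(\log(1/\nu))$ by
\[
\mu\,e^{T\Re\Lambda}=\nu^{-4}.
\]

\emph{Step 3: the perturbed motion.} Suppose, for contradiction, that $\|\mathbf v(t)-v\|_\infty\le\eps$ for a.e.\ $t<1/\eps$. Averaging over $\partial\Omega$ gives $|\xi+e_z|\le\eps$. The displacement of the sphere is therefore $X(t)=-te_z+O(\eps t)$. We pass to the frame at rest, and to local units, by setting
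\[
\mathsf v(x,t)=w_0^{-1}\,\mathbf v\big(x_0+dx-X(t'),\,t'\big),\qquad t'=\frac d{w_0}\,t=\frac{4\nu\tau_0}\eps\,t .
\]
For $t\le T$ we have $t'<1/\eps$, and $\mathsf v$ solves the Navier--Stokes equations with viscosity $\nu$ in $\mathcal B\times(0,T)$. During this time the station $\tau$ of the points of $\mathcal B$ remains equal to $\tau_0(1+O(\nu T))$. The axis of the wake moves by $O(\nu^2T)$ in local units. Moreover $\eps/w_0=O(\nu^2)$. Hence, by Theorem \ref{th:wake}, $w=\mathsf v-V_0$ satisfies
\[
|w|\le C\nu T\le\nu^{3/4}\qquad\text{in }\mathcal B\times(0,T).
\]
It solves
\[
\partial_tw+\Div(V_0\odot w+w\otimes w)+\nabla q=\nu\Delta w+\nu\Delta V_0,\qquad w(0)=V-V_0+\mu\,\Re\phi .
\]
We may apply $\sT_j$ to this equation, because its adjoint produces solenoidal test functions supported in $\mathcal B$. By Lemma \ref{le:loc}, the fields $Y_j=\sT_jw$ satisfy
\[
\|\partial_tY_j-\sL_\nu Y_j\|_{H^{-1}}\le C\nu^{3/4}y_{j-1}(w)+O(\nu^\infty).
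\]

\emph{Step 4: growth.} Let $\|\cdot\|_\gamma$ be the norm of $L^2(0,T)$, or of $L^2(0,T;L^2)$, with weight $e^{-\gamma t}$. For $N\le j\le2N$, \eqref{eq:slow} and \eqref{eq:packet} give $\|Y_j(0)-\mu\Re\phi\|_2\le C\nu\mu$. Lemma \ref{le:lin} and \eqref{eq:packet} then yield
\begin{equation}\label{eq:it}
\|Y_j-\mu\,\Re(e^{\Lambda t}\phi)\|_\gamma\le C\nu\mu+C\nu^{1/4}\|y_{j-1}(w)\|_\gamma .
\end{equation}
Since $\gamma>\Re\Lambda$, this and Lemma \ref{le:loc} imply
\[
\|y_j(w)\|_\gamma\le C\mu+C\nu^{1/4}\|y_{j-1}(w)\|_\gamma .
\]
We start from the trivial bound $y_{N-1}(w)\le C\nu^{-3}$ and iterate $N$ times. This gives $\|y_{2N-1}(w)\|_\gamma\le C\mu+C\nu^{N/4-3}\le C\mu$. So \eqref{eq:it} with $j=2N$ becomes
\[
\|Y_{2N}-\mu\,\Re(e^{\Lambda t}\phi)\|_\gamma\le C\nu^{1/4}\mu .
\]
By \eqref{eq:gap}, $e^{(\gamma-\Re\Lambda)T}\le\nu^{-1/8}$. Restricting to the last unit of time, we obtain
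\[
\|Y_{2N}\|_{L^2(T-1,T;L^2)}\ge\nu^{-4}\big(C^{-1}-C\nu^{1/8}\big).
\]
On the other hand, $|w|\le1$ in $\mathcal B$, so $\|Y_{2N}(t)\|_2\le C\nu^{-3}$ by Lemma \ref{le:loc}. For small $\nu$ the two bounds contradict each other.
\end{proof}

We close with some comments on Theorem \ref{th:main}.

\begin{remark}
The theorem excludes every stability estimate with polynomial losses. More precisely, there is no $n$ such that, for a sequence of symmetric falls with $\lambda\to\infty$, all data with $\|\varphi\|_{W^{n,2}}\le\lambda^{-n}$ admit a solution with $\|\mathbf v(t)-v\|_\infty\le\lambda^n\|\varphi\|_{W^{n,2}}$ for all $t$. Estimates of this type do hold for three-dimensional Couette flow \cite{BGM}, in spite of its transient growth. The conclusion does not depend on our choice of units. Indeed, $a=\eps\,\mathrm{Re}$ with $\mathrm{Re}=\mathsf UR_{\mathscr S}/\nu_0$. Since small Reynolds numbers correspond to small $\lambda$, we have $\eps/C\le a\le1$.
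\end{remark}

\begin{remark}
The equations of motion of the sphere were not used in the proof of Theorem \ref{th:main}. Both theorems therefore hold for every symmetric steady flow past a \emph{fixed} sphere, with $\mathsf F$ equal to the drag divided by the density. In that case $\eps\le1/(6\pi\,\mathrm{Re})$, so they apply at all large Reynolds numbers. The shape of the body entered only through the bound on its diameter and the vanishing of $\psi$ and $\nabla\psi$ on it. Hence the same proofs apply to any fixed smooth body of revolution that is diffeomorphic to a ball and aligned with the stream.
\end{remark}

\begin{remark}
The size $\eps$ reached by the disturbance is the depth of the wake at the station where it grows, up to the factor $4\pi\tau_0$. The theorem makes no statement about the behavior as $t\to\infty$ for fixed $\lambda$. In particular, it does not decide whether the symmetric fall is unstable in the sense of Lyapunov.
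\end{remark}

\end{document}
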